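\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\EM}{\operatorname{EM}}
\newcommand{\MET}{\operatorname{MET}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\cI}{\mathcal{I}}

\title{Tight Hardness of Approximation for $0$-Extension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of $0$-Extension consists of an edge-weighted graph, a set of $k$ terminals, and a metric on the terminals. Every vertex must be assigned to a terminal, and every terminal to itself, so that the weighted sum of the distances across the edges is as small as possible. The algorithm of Fakcharoenphol, Harrelson, Rao, and Talwar~\cite{FHRT03} has ratio $O(\log k/\log\log k)$. Chen and Zhu~\cite{CZ26} recently proved an $\Omega(\log^{1-\varepsilon}k)$ integrality gap for the earthmover relaxation, for every fixed $\varepsilon>0$.

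We prove that the integrality gaps of both the earthmover relaxation and the metric relaxation are $\Theta(\log k/\log\log k)$, for all $k\geq4$. By the reduction of Manokaran, Naor, Raghavendra, and Schwartz~\cite{MNRS08}, the algorithm of~\cite{FHRT03} is therefore optimal up to a constant factor under the Unique Games Conjecture. More generally, for terminal metrics of aspect ratio at most $\Delta$, the earthmover gap is $\Theta(\min\{\log k/\log\log k,\sqrt\Delta\})$. Our instance is a tower of $\Theta(\log\log k)$ levels of expanders in which one set of edges serves all levels. A stopping-time argument analyzes it without any loss per level.
\end{abstract}

\tableofcontents

\section{Introduction}

Karzanov~\cite{Kar98} introduced $0$-Extension, a generalization of Multiway Cut in which the price of cutting an edge depends on the two parts that it joins. An instance $\cI=(G,w,T,D)$ specifies a graph $G=(V,E)$, weights $w:E\to\mathbb R_{\geq0}$, a set $T\subseteq V$ of $k$ terminals, and a metric $D$ on $T$. An \emph{assignment} is a map $f:V\to T$ that fixes $T$ pointwise. Its cost is
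\[
\sum_{uv\in E}w_{uv}\,D(f(u),f(v)),
\]
and $\OPT(\cI)$ is the least cost of an assignment. The \emph{aspect ratio} of $D$ is its largest distance divided by its smallest nonzero distance.

The known algorithms round one of two linear programs. The value $\MET(\cI)$ of the \emph{metric relaxation}~\cite{Kar98} is the minimum of $\sum_{uv}w_{uv}\,d(u,v)$ over all semimetrics $d$ on $V$ that extend $D$. The \emph{earthmover relaxation} of Chekuri, Khanna, Naor, and Zosin~\cite{CKNZ04} gives each vertex $v$ a probability distribution $\mu_v$ on $T$, where $\mu_a$ is the point mass at $a$ for $a\in T$. Its value is
\[
\EM(\cI):=\min_\mu\sum_{uv\in E}w_{uv}\,W_D(\mu_u,\mu_v),
\]
where $W_D(\mu,\nu)$ is the minimum of $\E D(y,y')$ over all couplings $(y,y')$ of $\mu$ and $\nu$. One always has $\MET\leq\EM\leq\OPT$.

C\u{a}linescu, Karloff, and Rabani~\cite{CKR05} proved $\OPT\leq O(\log k)\MET$, and Fakcharoenphol, Harrelson, Rao, and Talwar~\cite{FHRT03} reduced the factor to $O(\log k/\log\log k)$. Karloff, Khot, Mehta, and Rabani~\cite{KKMR09} proved $\OPT\leq O(\sqrt\Delta)\EM$ for aspect ratio at most $\Delta$. For a long time the best lower bound on the gap was $\Omega(\sqrt{\log k})$, for the metric relaxation~\cite{CKR05} and for the earthmover relaxation~\cite{KKMR09}. Schwartz and Tur~\cite{ST21} obtained $\Omega(\log^{2/3}k)$ for the former. Very recently, Chen and Zhu~\cite{CZ26} obtained $\Omega(\log^{1-\varepsilon}k)$ for the latter, for every constant $\varepsilon>0$ and infinitely many $k$. This fixes the exponent of $\log k$, but leaves a factor $\log^{o(1)}k$ undetermined.

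\subsection{Our Results}

We determine the integrality gap up to a constant factor.

\begin{theorem}\label{thm:gap}
There is an absolute constant $c_0>0$ with the following property. For every integer $k\geq4$ and every $\Delta\geq1$, there is an instance $\cI$ with exactly $k$ terminals and aspect ratio at most $\Delta$ such that
\[
\frac{\OPT(\cI)}{\EM(\cI)}\geq c_0\min\left\{\frac{\log k}{\log\log k},\ \sqrt\Delta\right\}.
\]
\end{theorem}

This matches the upper bounds of~\cite{FHRT03,KKMR09} for all $k$ and $\Delta$. In particular, with no restriction on the aspect ratio, both relaxations have integrality gap $\Theta(\log k/\log\log k)$.

Manokaran, Naor, Raghavendra, and Schwartz~\cite{MNRS08} proved the following under the Unique Games Conjecture~\cite{Kho02}. If a fixed instance with terminal metric $(T,D)$ has $\OPT/\EM=\alpha$, then for every $1\leq\alpha'<\alpha$ it is NP-hard to approximate $0$-Extension with that terminal metric within a factor $\alpha'$. Theorem~\ref{thm:gap} thus gives optimal hardness.

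\begin{theorem}\label{thm:hard}
Assume the Unique Games Conjecture. For every sufficiently large fixed $k$, approximating $0$-Extension with exactly $k$ terminals within a factor $(c_0/2)\log k/\log\log k$ is NP-hard.
\end{theorem}

A proof of the conjecture was announced in~\cite{OAI26}. None of our arguments uses it; if it is correct, Theorem~\ref{thm:hard} is unconditional.

We also obtain a tight bound for vertex sparsifiers. For an assignment $f$, let $G_f$ be the graph on $T$ obtained by contracting each set $f^{-1}(a)$ to $a$, with the weights read as capacities. A convex combination of such graphs is a flow sparsifier of \emph{quality} $\alpha$ if every multicommodity flow that it supports can be routed in $G$ with congestion $\alpha$. Quality $O(\log k/\log\log k)$ is always achievable in this way~\cite{CLLM10,EGK14}.

\begin{corollary}\label{cor:sparsifier}
For every $k\geq4$, there is a graph with $k$ terminals for which every convex combination of the graphs $G_f$ has quality $\Omega(\log k/\log\log k)$.
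\end{corollary}

\subsection{Overview of Our Approach}

We keep the outline of Chen and Zhu~\cite{CZ26}, which builds on the random extensions of Schwartz and Tur~\cite{ST21}. The terminal metric comes from a tower of $t$ graphs, each obtained from the previous one by inserting expanders of size about $n$. The fractional solution averages over the last level. A cheap assignment must collapse the clouds of the tower, one level after another, and a collapse at the top makes the terminal edges expensive.

In~\cite{CZ26}, $t$ is a constant. The tight bound needs $t=\Theta(\log\log n)$, a constant ratio between consecutive scales, and an integral cost of $\Omega(\log n)$ against a fractional cost of $O(1)$. Three features of their proof stand in the way: every level has its own edges, which add to the fractional cost; the degrees and sparsity constants grow with $t$; and the fraction of exceptional vertices is multiplied by a constant at each level. We remove these losses in turn.

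\paragraph{One set of edges for all levels.}
We replace each edge by $N$ parallel paths of the same length, called \emph{threads}, and glue them so that their middle thirds form an expander. No new length is created, in the sense that the uniform measure on edges projects to the uniform measure at the previous level. The fractional cost is therefore $O(1)$ for any number of levels. Gluing parallel paths at every scale is the idea behind the spaces of Laakso~\cite{Laa00} and Cheeger and Kleiner~\cite{CK15}.

\paragraph{Two alternating random graphs.}
The entire tower is built from two fixed graphs of constant degree, used at even and at odd levels. Each level maps to its graph in a locally injective way, so all constants are independent of $t$. We show that an expander from one graph cannot be mapped with short edges into anything that locally looks like the other, unless most of it lands in a small ball. This is a variant of the fact that a random regular graph is an expander with respect to an independent one, asked by Kleinberg (see~\cite{MN15}) and proved by Altschuler, Dodos, Tikhomirov, and Tyros~\cite{ADTT25}. We prove the variant directly. As in~\cite{CZ26}, the proof extracts a forest from a small subgraph, using local sparsity in the sense of~\cite{ABLT06,CMM10}.

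\paragraph{A stopping time.}
Large girth and a Poincar\'e inequality show that a cheap edge never joins a collapsed vertex to an uncollapsed one. By expansion, the number of collapsed children of a cheap uncollapsed edge is at most a constant times the number of its expensive children. We descend the tower at random and stop at the first edge that is collapsed or expensive. The descent ends at an expensive edge with constant probability. The normalized cost is a martingale along the descent, so the total cost is large.

\subsection{Other Related Work}

\paragraph{Vertex sparsifiers.}
Englert et al.~\cite{EGK14} proved an $\Omega(\sqrt{\log k})$ lower bound for the sparsifiers in Corollary~\ref{cor:sparsifier}, and the gaps in~\cite{ST21,CZ26} improve it by the same duality that we use. Chen, Tan, and Yang~\cite{CTY26} study contraction-based sparsifiers that may keep additional vertices.

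\paragraph{Lipschitz extension.}
A Lipschitz map from a $k$-point subset of a metric space into a Banach space extends with loss $O(\log k/\log\log k)$~\cite{LN05}, and a loss of $\Omega(\sqrt{\log k})$ can be necessary~\cite{NR17}. That problem, like the problem of unrestricted flow sparsifiers~\cite{MM16}, allows averaging over terminals. Our instances have cheap averaged solutions, so we do not resolve either question.

\section{Preliminaries}

Logarithms are in base $2$. For a graph $G$, we write $d_G$ for its path metric, $B_G(x,r)$ for a closed ball, and $\delta_G(U)$ for the set of edges leaving $U$. Edges have length one unless stated otherwise. The \emph{cycle rank} of $G$ is the number of edges outside a maximal forest. Two parallel edges count as a cycle.

An \emph{immersion} is a graph homomorphism that is injective on the edges at each vertex. It sends a cycle to a closed non-backtracking walk, and such a walk contains a cycle with no more edges. Hence, if $Z$ immerses in $R$, then the girth of $Z$ is at least that of $R$, and the preimage of a forest is a forest.

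The distance $W_D$ is a jointly convex metric on distributions. If $\Psi:T\to\ell_1$ is $1$-Lipschitz, then $\|\E_\mu\Psi-\E_\nu\Psi\|_1\leq W_D(\mu,\nu)$. Every finite metric tree embeds isometrically in $\ell_1$.

We choose absolute constants in the order $m,\gamma,\kappa,\eta,\xi,\varepsilon,M$. Then $n$ is a sufficiently large power of two. None of these choices depends on the number $t$ of levels.

\section{Expander Towers}\label{sec:towers}

This section builds the tower. Section~\ref{sec:gadgets} describes the two graphs from which it is made, and Section~\ref{sec:random} proves that they exist. Section~\ref{sec:construction} defines the tower, and Section~\ref{sec:structure} compares distances at different levels.

\subsection{Cores, Gadgets, and Threads}\label{sec:gadgets}

Let $Q$ be the multigraph with vertices $s_i,s_i'$ for $i\in[m]$ and $a_c,a_c'$ for $c\in[2m]$. For all $i$ and $c$, it has the edges $s_ia_c$ and $a_c's_i'$. For each $c$, it also has $m$ parallel edges $a_ca_c'$. Thus $Q$ is bipartite and $2m$-regular, with $6m$ vertices. A \emph{lift} $R$ of $Q$ has vertex set $V(Q)\times[n]$. Over each edge $uv$ of $Q$ it has a perfect matching between $\{u\}\times[n]$ and $\{v\}\times[n]$.

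Put $N:=mn$. Let $S$ and $S'$ be the sets of $N$ vertices over the $s_i$ and over the $s_i'$, respectively. Let $A_c$ and $A_c'$ be the sets of $n$ vertices over $a_c$ and $a_c'$. The \emph{core} and the \emph{gadget} of color $c$ are
\[
H_c:=R[A_c\cup A_c'],\qquad Y_c:=R[S\cup A_c\cup A_c'\cup S'].
\]
A core is $m$-regular and bipartite, with $2n$ vertices and $N$ edges. In the gadget, each vertex of $S\cup S'$ has degree one, and each core vertex has $m$ neighbors in $S\cup S'$. We can therefore split the edges of $Y_c$ into $N$ paths with three edges each, running through $S,A_c,A_c',S'$ in this order. We fix such a splitting and call the paths \emph{threads}. They match $S$ with $S'$, and each core edge is the middle edge of exactly one thread.

\begin{lemma}\label{lem:lifts}
There are absolute constants $m\geq2$, $\gamma>0$, and $\kappa>0$ such that, for every sufficiently large power of two $n$, there are lifts $R^0,R^1$ of $Q$ with the following properties. Here $g:=\lfloor\gamma\log n\rfloor$, $R$ is either of the two lifts, $R^*$ is the other one, and $H$ is any core of $R$, with sides $A$ and $A'$.
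\begin{enumerate}
\item[(P1)] Every cycle of $R$ has more than $g$ edges, and every ball of radius $g$ in $R$ has at most $n^{0.1}$ vertices.
\item[(P2)] Every $U\subseteq V(H)$ with $|U|\leq n$ satisfies $|\delta_H(U)|\geq100|U|$.
\item[(P3)] Every subgraph $G'$ of $R$ with at most $\sqrt n$ vertices has cycle rank at most $\kappa|E(G')|/\log n$.
\item[(P4)] Let $\phi:V(H)\to V(R^*)$ be any map. Call $y\in V(R^*)$ \emph{light} if $|\phi^{-1}(B_{R^*}(y,g))|\leq n^{3/4}$. Then at most $70n$ edges $aa'$ of $H$, with $a\in A$, have $\phi(a)$ light and $d_{R^*}(\phi(a),\phi(a'))\leq g$.
\end{enumerate}
\end{lemma}

Property (P2) has two standard consequences. First, a ball of $H$ with at most $n$ vertices grows by a factor at least $1+100/m$ when its radius increases by one. So there is a constant $\eta$ such that every gadget has diameter at most $\eta\log n$, even if interior points of edges are included. Second, every $h:V(H)\to\ell_1$ satisfies
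\begin{equation}\label{eq:core}
\E_{a,b\in V(H)}\|h(a)-h(b)\|_1\leq m\,\E_{aa'\in E(H)}\|h(a)-h(a')\|_1 .
\end{equation}
Indeed, for the indicator of a set $U$ with $|U|\leq n$, the left side is at most $|U|/n$ and the right side is $|\delta_H(U)|/n$. The general case follows by integrating over the level sets of each coordinate.

\subsection{Random Lifts of Large Girth}\label{sec:random}

Set $\gamma:=1/(20\log(2m))$. For large $n$, a ball of radius $g$ in a graph of maximum degree $2m$ then has at most $n^{0.1}$ vertices. Let $\mathcal L$ be the set of lifts with no cycle of at most $g$ edges. A \emph{potential edge} consists of an edge $\beta$ of $Q$ and a vertex over each end of $\beta$. The next lemma lets us take union bounds inside $\mathcal L$. Its proof is a switching argument in the style of~\cite{ES63,MWW04}.

\begin{lemma}\label{lem:switch}
For fixed $m$ and large $n$, the set $\mathcal L$ is nonempty. If $R\in\mathcal L$ is uniformly random and $J$ is a set of potential edges with at most $n/8$ members over each edge of $Q$, then $\Pr[J\subseteq E(R)]\leq(1.2/n)^{|J|}$.
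\end{lemma}

\begin{proof}
A \emph{partial lift} has a matching, not necessarily perfect, over each edge of $Q$, and has no cycle of at most $g$ edges. Suppose that $x$ and $y$ lie over the two ends of $\beta$ and are unmatched over $\beta$. Let $x'y'$ be an edge over $\beta$, with $x'$ over the same end as $x$, such that $x'$ and $y'$ are at distance more than $g$ from $\{x,y\}$. A \emph{switch} replaces $x'y'$ by $xy'$ and $x'y$.

The result of a switch is again a partial lift. Indeed, a cycle through a new edge contains a path of old edges, other than $x'y'$, from $x'$ or $y'$ to another of the four vertices. Every such path has at least $g$ edges. Note also that the distance condition excludes at most $2n^{0.1}$ edges over $\beta$.

Take a partial lift with as many edges as possible, and suppose that $x,y$ as above exist. Every unmatched vertex over the same end as $y$ is within distance $g$ of $x$, since otherwise we could join it to $x$. Hence there are at least $n-n^{0.1}$ edges over $\beta$. A switch is then available and increases the number of edges, a contradiction. So $\mathcal L\neq\varnothing$.

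Now let $xy\in J$ lie over $\beta$, and put $J_0:=J\setminus\{xy\}$. Given $R\in\mathcal L$ containing $J$, delete $xy$ and switch with an edge $x'y'\notin J_0$. There are at least $7n/8-2n^{0.1}\geq n/1.2$ choices. Each gives a member of $\mathcal L$ containing $J_0$, in which the partners of $x$ and $y$ over $\beta$ determine $x'y'$ and $R$. Thus $\Pr[J\subseteq E(R)]\leq(1.2/n)\Pr[J_0\subseteq E(R)]$, and induction on $|J|$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lifts}]
Choose $R^0,R^1\in\mathcal L$ independently and uniformly. Then (P1) holds. We show that each other property fails with probability $o(1)$. There are only $4m$ cores, so it is enough to consider one.

\emph{Property (P2).} Fix $U$ of size $u$, where $1\leq u\leq n$. By symmetry, assume $|U\cap A'|\leq u/2$. Fix $\lceil u/8\rceil\leq n/8$ vertices of $U\cap A$. Between $mu/8$ and $mu$ core edges start at these vertices. If $U$ violates (P2), then all but $100u$ of those edges end in $U\cap A'$. There are at most $\binom{mu}{100u}\leq m^{100u}$ choices for the exceptions, and at most $u/2$ choices for the other end of each remaining edge. There are at most $(6n/u)^u$ sets of size $u$. By Lemma~\ref{lem:switch}, one of them violates (P2) with probability at most
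\[
\left[\frac{6n}{u}\,m^{100}\left(\frac{0.6u}{n}\right)^{m/8-100}\right]^u\leq\left(\frac u{2n}\right)^u,
\]
provided that $m$ is a sufficiently large absolute constant. We fix such an $m$. The sum over $u$ is $o(1)$.

\emph{Property (P3).} Cycle rank is additive over components, so consider a connected violating subgraph with $v\leq\sqrt n$ vertices. It has a cycle, so $v>g$ and it has at least $v$ edges. It therefore contains a spanning tree and $b:=\lceil\kappa v/\log n\rceil$ further edges.

We count such configurations of potential edges. There are $6mn$ choices for a root and at most $4^v$ ordered tree shapes. Each tree edge has at most $2mn$ choices. For the further edges, there are at most $2^{2mv}$ ways to choose one end of each together with its edge of $Q$, and at most $v^b$ ways to choose their other ends. By Lemma~\ref{lem:switch}, for some constant $C=C(m)$, the probability that some configuration occurs is at most
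\[
nC^v(1.2v/n)^b\leq nC^vn^{-b/3}\leq nC^v2^{-\kappa v/3}.
\]
With $\kappa:=3\log C+6/\gamma$, the sum over $v>g$ is $O(1/n)$.

\emph{Property (P4).} Condition on $R^*$ and fix $\phi$. At most $mn^{7/4}$ potential core edges satisfy the two conditions in (P4). Suppose that more than $70n$ of them are present. Keep an eighth, rounded down, of those over each of the $m$ parallel edges of $Q$. At least $z:=8.5n$ edges remain, with at most $n/8$ over each edge of $Q$. By Lemma~\ref{lem:switch}, this has probability at most
\[
\binom{\lfloor mn^{7/4}\rfloor}{z}\left(\frac{1.2}{n}\right)^z\leq(mn^{-1/4})^{8.5n}=n^{-(2.125-o(1))n}.
\]
There are only $(6mn)^{2n}=n^{(2+o(1))n}$ maps $\phi$.
\end{proof}

\subsection{Construction of the Tower}\label{sec:construction}

We first describe a single step, in which each edge of a graph becomes a gadget.

\begin{definition}[Threaded extension]
Let $X$ be a connected bipartite graph of maximum degree at most $2m$, and let $R$ be a lift of $Q$. Call the two sides of $X$ left and right. Fix a proper edge coloring with colors in $[2m]$, which exists by K\H{o}nig's theorem. The graph $X*R$ has a copy of $S$ for each left vertex and a copy of $S'$ for each right vertex. For each edge $uv$ of color $c$, it has a copy of $Y_c$, whose sets $S$ and $S'$ are the copies belonging to $u$ and $v$. All other vertices of different gadgets are distinct.
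\end{definition}

Edges of $X$ with a common endpoint have different colors. Sending each copied vertex to its original is therefore an immersion $X*R\to R$. In particular, $X*R$ is bipartite and has maximum degree at most $2m$. If the gadgets are connected, so is $X*R$. Subdividing every edge into the same number of pieces preserves these three properties, so the step can be repeated.

\begin{definition}[Tower]
Let $M$ be a positive multiple of $3$, and let $t\geq2$. The graph $X_t$ is a single edge $e_*$. For $j=t,\ldots,1$, put
\[
R_j:=R^{\,j\bmod2},\qquad Z_j:=X_j*R_j,
\]
and obtain $X_{j-1}$ by subdividing every edge of $Z_j$ into $M/3$ edges. Every edge of $X_j$ has length $M^j$. We write $d_j$ for the resulting metric, and set $\sigma_j:=M^j\log n$.
\end{definition}

We regard each $X_j$ as a length space that includes the interior points of its edges. We measure distances in $Z_j$ by counting edges; one edge of $Z_j$ has length $M^j/3$ in $X_{j-1}$.

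Let $j\geq1$. The \emph{children} of a vertex of $X_j$ are the $N$ vertices in its copy of $S$ or $S'$. An edge $e=uv$ of $X_j$ has $N$ threads. Each is now a path in $X_{j-1}$ with $M$ edges and total length $M^j$, and together they match the children of $u$ with those of $v$. The $MN$ edges on these threads are the \emph{children} of $e$. We denote the core in the gadget of $e$ by $H_e$. Its vertices are vertices of $X_{j-1}$, each lying on $m$ threads, and its edges correspond to the middle thirds of the threads.

\subsection{Structural Properties}\label{sec:structure}

Let $p_j:X_{j-1}\to X_j$ map each thread of each edge $e$ isometrically onto $e$, sending the children of a vertex to that vertex. This is well defined, because threads of $e$ meet only at equal distances from their left ends. Put $\pi_j:=p_j\circ\cdots\circ p_1$, with $\pi_0$ the identity.

\begin{lemma}\label{lem:distance}
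For $1\leq j\leq t$, every cycle of $X_{j-1}$ has length at least $\gamma\sigma_j/3$. For $0\leq j\leq t$ and $x,y\in X_0$,
\[
d_j(\pi_jx,\pi_jy)\leq d_0(x,y)\leq d_j(\pi_jx,\pi_jy)+2\eta\sigma_j .
\]
\end{lemma}

\begin{proof}
The first claim follows from (P1) and the immersion $Z_j\to R_j$. Each $p_j$ preserves the lengths of paths, which gives the lower bound on $d_0$.

For the upper bound, let $x,y\in X_{j-1}$ and take a shortest path from $p_jx$ to $p_jy$. Starting at $x$, lift this path by following threads. This is possible because every child of a vertex $v$ starts a thread of every edge at $v$. The lifted path has the same length, and it ends in a gadget that contains $y$. Hence
\[
d_{j-1}(x,y)\leq d_j(p_jx,p_jy)+\eta\sigma_j .
\]
Iterate this inequality and use $\sigma_1+\cdots+\sigma_j\leq2\sigma_j$.
\end{proof}

\section{The Integrality Gap Instance}\label{sec:instance}

We now turn the tower into an instance and bound its fractional cost.

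\subsection{Construction of the Instance}

The terminals are $T:=V(X_0)$, with metric $D:=d_0$. The nonterminals are the vertices of $X_1$, which we regard as disjoint from $T$. Fix an endpoint $o$ of $e_*$. Let $C_o\subseteq V(X_1)$ be the set of its $N^{t-1}$ descendants in $X_1$. For every $x\in C_o$, choose one child $\hat x\in T$. The instance $\cI_{n,t}$ has two kinds of edges:
\begin{itemize}
\item the edges of $X_1$, each of weight $1/(M|E(X_1)|)$;
\item a \emph{terminal edge} $x\hat x$ for each $x\in C_o$, of weight $1/(\sigma_1|C_o|)$.
\end{itemize}
The graph $X_0$ has $(MN)^t$ edges, all of length one. Together with Lemma~\ref{lem:distance}, this gives
\begin{equation}\label{eq:size}
|T|\leq2(MN)^t,\qquad\text{aspect ratio of }D\leq(1+2\eta)\sigma_t .
\end{equation}

\subsection{A Fractional Solution of Constant Cost}

\begin{lemma}\label{lem:fractional}
We have $\EM(\cI_{n,t})\leq1+\eta$.
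\end{lemma}

\begin{proof}
For $x\in V(X_1)$, let $\mu_x$ be uniform on the children of $x$. For an edge $uv$ of $X_1$, its threads couple $\mu_u$ and $\mu_v$ at distance at most $M$. These edges thus cost at most $1$ in total. All children of $x\in C_o$ lie in one gadget, so they are within distance $\eta\sigma_1$ of $\hat x$. The terminal edges thus cost at most $\eta$ in total.
\end{proof}

\section{Mapping a Core with Short Edges}\label{sec:maps}

The following lemma is the reason for alternating between two lifts. It says that a core of one lift has no faithful copy, even with fairly long edges, in a graph that immerses in the other. Put
\[
\xi:=\min\left\{\frac\gamma2,\ \frac1{\kappa m},\ \frac1{3m}\right\}.
\]

\begin{lemma}\label{lem:maps}
Let $H$ be a core of one of the two lifts, and let $\lambda:Z\to R^*$ be an immersion of a finite graph into the other. Suppose that $F:V(H)\to V(Z)$ satisfies
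\[
d_Z(F(a),F(a'))\leq\xi\log n
\]
for all but at most $10n$ edges $aa'$ of $H$. Then more than $n$ vertices of $H$ have images at pairwise distance at most $\log n$.
\end{lemma}

\begin{proof}
We discard edges of $H$ in three steps, until the ends of each remaining edge map into a common small tree.

First, put $\phi:=\lambda\circ F$. Discard the at most $10n$ exceptional edges and the at most $70n$ edges described in (P4). For each remaining edge $aa'$, with $a\in A$, choose a shortest path $P_{aa'}$ from $F(a)$ to $F(a')$. It has at most $\xi\log n\leq g$ edges, and $\lambda$ does not increase distances, so $\phi(a)$ is not light. By (P1), each vertex of $H$ maps into at most $n^{0.1}$ of the balls of radius $g$. Hence at most $2n\cdot n^{0.1}/n^{3/4}=2n^{0.35}$ vertices of $R^*$ are not light. All the walks $\lambda(P_{aa'})$ therefore lie in a set of at most $2n^{0.45}\leq\sqrt n$ vertices.

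Second, let the \emph{load} of an edge of $R^*$ be the number of times these walks traverse it. The total load is at most $N\xi\log n$. Scan the edges of positive load in nonincreasing order of load, and reject an edge if it closes a cycle with the edges accepted so far. For each $i\geq1$, the number of rejected edges of load at least $i$ is the cycle rank of the subgraph formed by all edges of load at least $i$. By (P3), this is at most a fraction $\kappa/\log n$ of the edges of that subgraph. Summing over $i$, the rejected edges have total load at most $\kappa N\xi\leq n$. Discard the at most $n$ edges of $H$ whose walks use a rejected edge. The remaining paths lie in the preimage of the accepted forest. This preimage is a forest in $Z$, and we include all vertices of $Z$ in it.

Third, root each tree of this forest and put $\Lambda:=\lfloor\frac12\log n\rfloor$. For a residue $i$ modulo $\Lambda$, delete the forest edges whose deeper endpoint has depth congruent to $i$. The resulting components have diameter at most $2\Lambda\leq\log n$. Each forest edge is deleted for exactly one residue. For some residue, at most $N\xi\log n/\Lambda\leq3N\xi\leq n$ of the remaining paths therefore contain a deleted edge. Discard the corresponding edges of $H$.

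Partition $V(H)$ according to the component that contains $F(a)$. Only discarded edges cross this partition, and there are at most $82n$ of them. If every part had at most $n$ vertices, (P2) would give at least $100\cdot2n/2=100n$ crossing edges. So some part has more than $n$ vertices.
\end{proof}

\section{The Integral Lower Bound}\label{sec:integral}

We fix the last two constants. Put $\varepsilon:=\xi/25$, and let $M$ be a multiple of $3$ with
\begin{equation}\label{eq:M}
\varepsilon M\geq12m+49+2\eta .
\end{equation}
This is legitimate because $m$, $\eta$, and $\varepsilon$ do not depend on $M$. Our goal is the following bound.

\begin{lemma}\label{lem:integral}
For every sufficiently large power of two $n$ and every $t\geq2$,
\[
\OPT(\cI_{n,t})\geq\varepsilon\min\left\{\frac{\log n}{M(1+Mm^2)},\ M^{t-1}\right\}.
\]
\end{lemma}

Fix an assignment $f$ for the rest of the proof. Section~\ref{sec:labels} averages its labels and costs over the tower. Sections~\ref{sec:cheap} and~\ref{sec:children} describe how a collapse passes along edges and between levels. Section~\ref{sec:stopping} gives the stopping-time argument and deduces the main results.

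\subsection{Label Distributions and a Poincar\'e Inequality}\label{sec:labels}

For $v\in V(X_1)$, let $\nu_v$ be the point mass at $f(v)$. For $uv\in E(X_1)$, put $\Phi(uv):=D(f(u),f(v))$. For $j\geq2$, a vertex $v$ of $X_j$, and an edge $e$ of $X_j$, define recursively
\[
\nu_v:=\frac1N\sum_{v'\text{ child of }v}\nu_{v'},\qquad
\Phi(e):=\frac1N\sum_{e'\text{ child of }e}\Phi(e').
\]
For a thread $\tau$ of $e$, let $\Phi(\tau)$ be the sum of $\Phi$ over its edges. Then $\Phi(e)=\E_\tau\Phi(\tau)$, where $\tau$ is a uniformly random thread of $e$. Convexity, the triangle inequality, and induction give
\begin{equation}\label{eq:transport}
W_D(\nu_u,\nu_v)\leq\Phi(uv)\quad\text{for every edge }uv,\qquad
W_D(\nu_x,\nu_{x'})\leq\Phi(\tau)\quad\text{for vertices }x,x'\text{ on }\tau .
\end{equation}
Since an edge has $MN$ children, we also have
\begin{equation}\label{eq:martingale}
\frac{\Phi(e)}{M^j}=\E_{e'\text{ child of }e}\ \frac{\Phi(e')}{M^{j-1}}\qquad\text{for }e\in E(X_j),\ j\geq2 .
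\end{equation}
In particular, the total cost of the edges of $X_1$ under $f$ is exactly $\Phi(e_*)/M^t$.

The next lemma is analogous to the Poincar\'e inequality of~\cite{CK15}. Its constant $K:=2m+8$ does not depend on the level.

\begin{lemma}\label{lem:poincare}
Let $\Psi:T\to\ell_1$ be $1$-Lipschitz, and put $\bar\Psi(v):=\E_{y\sim\nu_v}\Psi(y)$. If $j\geq1$ and $v$ is an endpoint of $e\in E(X_j)$, then
\[
\dev(v):=\E_{y\sim\nu_v}\|\Psi(y)-\bar\Psi(v)\|_1\leq K\Phi(e).
\]
\end{lemma}

\begin{proof}
We use induction on $j$. For $j=1$, the left side is zero. Let $j\geq2$, and let $v_\tau$ be the child of $v$ on a thread $\tau$ of $e$. By~\eqref{eq:transport}, the values of $\bar\Psi$ at two vertices of $\tau$ differ by at most $\Phi(\tau)$, and the values of $\dev$ differ by at most $2\Phi(\tau)$. Some edge $e'$ of $\tau$ has $\Phi(e')\leq\Phi(\tau)/M$. The induction hypothesis at an endpoint of $e'$ gives
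\[
\dev(v_\tau)\leq(K/M+2)\Phi(\tau).
\]
Choosing a uniform thread and then one of its two core vertices at random gives a uniform vertex of $H_e$. So, for independent uniform threads $\tau$ and $\tau'$, inequality~\eqref{eq:core} yields
\[
\E\|\bar\Psi(v_\tau)-\bar\Psi(v_{\tau'})\|_1
\leq2\Phi(e)+\E_{a,b\in V(H_e)}\|\bar\Psi(a)-\bar\Psi(b)\|_1\leq(2+m)\Phi(e).
\]
Since $\nu_v=\E_\tau\nu_{v_\tau}$, we conclude that
\[
\dev(v)\leq\E\dev(v_\tau)+\E\|\bar\Psi(v_\tau)-\bar\Psi(v_{\tau'})\|_1\leq(K/M+4+m)\Phi(e)\leq K\Phi(e).\qedhere
\]
\end{proof}

\subsection{Cheap Edges Preserve Collapse}\label{sec:cheap}

For a vertex $v$ of $X_j$, where $j\geq1$, define its \emph{radius}
\[
\theta(v):=\min_{z\in T}\E_{y\sim\nu_v}D(y,z),
\]
and let $z_v$ attain the minimum. By~\eqref{eq:transport}, $|\theta(u)-\theta(v)|\leq\Phi(uv)$ for every edge $uv$.

\begin{definition}
A vertex $v$ of $X_j$ is \emph{collapsed} if $\theta(v)\leq\varepsilon\sigma_j$. An edge $e$ of $X_j$ is \emph{cheap} if $\Phi(e)\leq\varepsilon\sigma_{j-1}$, and \emph{expensive} otherwise.
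\end{definition}

We show that a collapsed endpoint of a cheap edge has radius far below the threshold. This is what prevents errors from accumulating.

\begin{lemma}\label{lem:cheap}
If one endpoint of a cheap edge is collapsed, then so is the other.
\end{lemma}

\begin{proof}
Let $e=uv\in E(X_j)$ be cheap, with $v$ collapsed. Put $\rho:=\varepsilon\sigma_j$ and $z:=\pi_{j-1}(z_v)$. Since $8\varepsilon<\gamma/3$, Lemma~\ref{lem:distance} shows that all cycles of $X_{j-1}$ are longer than $8\rho$. The ball of radius $2\rho$ about $z$ is therefore a tree, and $d_{j-1}$ agrees on it with the tree metric.

We fold $X_{j-1}$ into this tree. For a point $x$ at distance $s\leq2\rho$ from $z$, let $\psi(x)$ be the point at distance $\min\{s,2\rho-s\}$ from $z$ on the geodesic from $z$ to $x$. For all other points, let $\psi(x):=z$. The map $\psi$ is continuous and has speed at most one along every edge, so it is $1$-Lipschitz. It also satisfies
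\[
d_{j-1}(x,\psi(x))\leq2\bigl(d_{j-1}(x,z)-\rho\bigr)_+ .
\]

Let $y,y'\sim\nu_v$ be independent, and write $x:=\pi_{j-1}y$ and $x':=\pi_{j-1}y'$. The tree embeds isometrically in $\ell_1$, so Lemma~\ref{lem:poincare}, applied to $\psi\circ\pi_{j-1}$, gives
\[
\E\,d_{j-1}(\psi(x),\psi(x'))\leq2K\Phi(e).
\]
The real function $h(y):=d_{j-1}(\pi_{j-1}y,z)$ is $1$-Lipschitz and has mean at most $\theta(v)\leq\rho$. The same lemma gives $\E(h-\rho)_+\leq\E|h-\E h|\leq K\Phi(e)$. By the triangle inequality, $\E\,d_{j-1}(x,x')\leq6K\Phi(e)$. Lemma~\ref{lem:distance} now yields
\[
\theta(v)\leq\E D(y,y')\leq6K\Phi(e)+2\eta\sigma_{j-1}.
\]
Finally, since $\Phi(e)\leq\sigma_{j-1}$, inequality~\eqref{eq:M} gives
\[
\theta(u)\leq\theta(v)+\Phi(e)\leq(6K+1+2\eta)\sigma_{j-1}\leq\varepsilon\sigma_j.\qedhere
\]
\end{proof}

Call a cheap edge \emph{collapsed} if both endpoints are collapsed, and \emph{spread} if neither is. By Lemma~\ref{lem:cheap}, every edge is exactly one of expensive, collapsed, and spread. All vertices of $X_1$ have radius zero, so $X_1$ has no spread edges.

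\subsection{The Children of a Spread Edge}\label{sec:children}

We next charge the collapsed children of a spread edge to its expensive children. The bound has no additive error.

\begin{lemma}\label{lem:children}
Let $j\geq2$, and let $e\in E(X_j)$ be spread. If $e$ has $b$ expensive children, then it has at most $Mm^2b$ collapsed children.
\end{lemma}

\begin{proof}
There are $Mmn$ children in all, so we may assume $b<n/m$. Call a thread of $e$ \emph{clean} if it has no expensive edge. At most $b$ threads are not clean. By Lemma~\ref{lem:cheap}, the vertices of a clean thread are all collapsed or all uncollapsed. Let $H:=H_e$, and let $U$ be the set of collapsed vertices of $H$. Then $|\delta_H(U)|\leq b$.

If $|U|\leq n$, then (P2) gives $|U|\leq b$. Every collapsed child lies on a thread that is not clean or that meets $U$. There are at most $(m+1)b$ such threads, and hence at most $M(m+1)b\leq Mm^2b$ collapsed children.

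It remains to rule out $|U|>n$. In that case, (P2) gives $|V(H)\setminus U|\leq b$. All but at most $(m+1)b\leq2n$ threads are then clean and have both core vertices in $U$. If $aa'$ is the core edge of such a thread $\tau$, then
\[
D(z_a,z_{a'})\leq\theta(a)+\Phi(\tau)+\theta(a')\leq2\varepsilon\sigma_{j-1}+M\varepsilon\sigma_{j-2}=3\varepsilon\sigma_{j-1}.
\]

Recall that $X_{j-2}$ is a subdivision of $Z_{j-1}$, whose edges have length $M^{j-1}/3$ in $X_{j-2}$. For $a\in V(H)$, let $F(a)$ be a vertex of $Z_{j-1}$ nearest to $\pi_{j-2}(z_a)$. For the edges $aa'$ above, Lemma~\ref{lem:distance} gives
\[
d_{Z_{j-1}}(F(a),F(a'))\leq9\varepsilon\log n+1\leq\xi\log n .
\]
Now $H$ is a copy of a core of $R_j$, while $Z_{j-1}$ immerses in the other lift $R_{j-1}$. Lemma~\ref{lem:maps} provides a set $U'\subseteq V(H)$ of more than $n$ vertices whose images are pairwise within $\log n$ edges. By Lemma~\ref{lem:distance} again, all $a,a'\in U'$ satisfy
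\[
D(z_a,z_{a'})\leq(\log n+1)M^{j-1}/3+2\eta\sigma_{j-2}\leq(1+2\eta)\sigma_{j-1}.
\]

Fix $a_0\in U'$ and put $h(x):=\E_{y\sim\nu_x}D(y,z_{a_0})$. We have $h\leq(2+2\eta)\sigma_{j-1}$ on $U\cap U'$. This set has at least $n-b\geq n/2$ elements, which is a quarter of $V(H)$. By~\eqref{eq:transport} and~\eqref{eq:core}, $\E_{a,a'\in V(H)}|h(a)-h(a')|\leq m\Phi(e)$. Restricting $a'$ to $U\cap U'$ shows that
\[
\E_{a\in V(H)}h(a)\leq(2+2\eta)\sigma_{j-1}+4m\Phi(e).
\]
Let $v$ be an endpoint of $e$. Compare each child of $v$ with the two core vertices on its thread, using~\eqref{eq:transport}. Since $e$ is cheap, we obtain from~\eqref{eq:M} that
\[
\theta(v)\leq h(v)\leq\E_{a\in V(H)}h(a)+\Phi(e)\leq(3+2\eta+4m)\sigma_{j-1}\leq\varepsilon\sigma_j .
\]
So $v$ is collapsed, contrary to the assumption that $e$ is spread.
\end{proof}

\subsection{The Stopping Time and the Terminal Edges}\label{sec:stopping}

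We can now bound the cost of $f$. The two cases below give the two terms of the minimum in Lemma~\ref{lem:integral}.

\begin{proof}[Proof of Lemma~\ref{lem:integral}]
\emph{Case 1: the vertex $o$ is not collapsed.} Start at $e_t:=e_*$. While the current edge $e_j$ is spread, move to a uniformly random child $e_{j-1}$. Let $e_s$ be the first edge that is not spread. It exists and has $s\geq1$, because $X_1$ has no spread edges.

The edge $e_*$ is not collapsed. By Lemma~\ref{lem:children}, at each step the conditional probability of moving to a collapsed edge is at most $Mm^2$ times that of moving to an expensive edge. Either move ends the descent. Summing over the steps gives
\[
\Pr[e_s\text{ is collapsed}]\leq Mm^2\Pr[e_s\text{ is expensive}].
\]
Hence $e_s$ is expensive with probability at least $1/(1+Mm^2)$, and then $\Phi(e_s)/M^s>\varepsilon\log n/M$. By~\eqref{eq:martingale}, the ratio $\Phi(e_j)/M^j$ is a nonnegative martingale along the descent, which has fewer than $t$ steps. The edges of $X_1$ therefore cost
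\[
\frac{\Phi(e_*)}{M^t}=\E\,\frac{\Phi(e_s)}{M^s}\geq\frac{\varepsilon\log n}{M(1+Mm^2)} .
\]

\emph{Case 2: the vertex $o$ is collapsed.} Let $x\in C_o$ be uniform. Then $f(x)$ has law $\nu_o$, so $\E D(f(x),z_o)\leq\varepsilon\sigma_t$. Moreover, $\pi_{t-1}(\hat x)$ is a uniform child of $o$.

Consider the children of $o$ within distance $4\varepsilon\sigma_t$ of $\pi_{t-1}(z_o)$ in $X_{t-1}$. They are pairwise within $24\varepsilon\log n\leq g$ edges in $Z_t$, which is a single gadget of $R_t$. By (P1), there are at most $n^{0.1}\leq N/2$ of them. Lemma~\ref{lem:distance} thus gives $\E D(\hat x,z_o)\geq2\varepsilon\sigma_t$. The terminal edges therefore cost
\[
\frac{\E D(f(x),\hat x)}{\sigma_1}\geq\frac{2\varepsilon\sigma_t-\varepsilon\sigma_t}{\sigma_1}=\varepsilon M^{t-1}.\qedhere
\]
\end{proof}

It remains to choose $n$ and $t$.

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
For a large power of two $n$, let $t\geq2$ be the least integer with $M^{t-1}\geq\log n$. By Lemmas~\ref{lem:fractional} and~\ref{lem:integral}, the instance $\cI_{n,t}$ has $\OPT/\EM=\Omega(\log n)$. Since $t=O(\log\log n)$ and $M^t\leq M^2\log n$, the bounds~\eqref{eq:size} give
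\[
\log|T|=O(\log n\log\log n),\qquad\text{aspect ratio of }D=O(\log^2n),
\]
with absolute implied constants.

Given $k$ and $\Delta$, put $\alpha:=\min\{\log k/\log\log k,\sqrt\Delta\}$ and $n:=2^{\lfloor c_1\alpha\rfloor}$, where $c_1>0$ is a small absolute constant. If $n$ is too small for the preceding lemmas, then $\alpha=O(1)$. In that case it suffices to take the uniform metric on $k$ terminals and one edge between two of them, which has ratio one. Otherwise, for small enough $c_1$, the instance $\cI_{n,t}$ has at most $k$ terminals, aspect ratio at most $\Delta$, and gap $\Omega(\alpha)$.

To reach exactly $k$ terminals, add isolated terminals, each at distance $\operatorname{diam}(T,D)$ from all others. This preserves the aspect ratio and does not increase $\EM$. It does not decrease $\OPT$, because sending all new terminals to one old terminal increases no distance.
\end{proof}

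\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply the theorem of~\cite{MNRS08} stated in the introduction to the instance of Theorem~\ref{thm:gap} with $\Delta=\log^2k$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparsifier}]
Take the same instance, and suppose that $\sum_fq_fG_f$ has quality $\alpha$. The demands equal to its own capacities can be routed in $G$ with congestion $\alpha$. Give each edge $uv$ of $G$ the length $W_D(\mu_u,\mu_v)$, where $\mu$ is an optimal earthmover solution. Every path between terminals $a$ and $b$ then has length at least $D(a,b)$. Computing the total length of the flow in two ways gives
\[
\OPT\leq\sum_fq_f\sum_{uv\in E}w_{uv}D(f(u),f(v))\leq\alpha\EM .
\]
Theorem~\ref{thm:gap} completes the proof.
\end{proof}

\begin{thebibliography}{CLLM10}
\small

\bibitem[ABLT06]{ABLT06} S.~Arora, B.~Bollob\'as, L.~Lov\'asz, and I.~Tourlakis. Proving integrality gaps without knowing the linear program. \emph{Theory of Computing} 2, 2006.

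\bibitem[ADTT25]{ADTT25} D.~J. Altschuler, P.~Dodos, K.~Tikhomirov, and K.~Tyros. Discrete Poincar\'e inequalities and universal approximators for random graphs. arXiv:2506.17433, 2025.

\bibitem[CK15]{CK15} J.~Cheeger and B.~Kleiner. Inverse limit spaces satisfying a Poincar\'e inequality. \emph{Anal. Geom. Metr. Spaces} 3, 2015.

\bibitem[CKNZ04]{CKNZ04} C.~Chekuri, S.~Khanna, J.~Naor, and L.~Zosin. A linear programming formulation and approximation algorithms for the metric labeling problem. \emph{SIAM J. Discrete Math.} 18, 2004.

\bibitem[CKR05]{CKR05} G.~C\u{a}linescu, H.~Karloff, and Y.~Rabani. Approximation algorithms for the 0-extension problem. \emph{SIAM J. Comput.} 34, 2005.

\bibitem[CLLM10]{CLLM10} M.~Charikar, T.~Leighton, S.~Li, and A.~Moitra. Vertex sparsifiers and abstract rounding algorithms. \emph{FOCS}, 2010.

\bibitem[CMM10]{CMM10} M.~Charikar, K.~Makarychev, and Y.~Makarychev. Local global tradeoffs in metric embeddings. \emph{SIAM J. Comput.} 39, 2010.

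\bibitem[CTY26]{CTY26} Y.~Chen, Z.~Tan, and M.~Yang. Lower bounds on flow sparsifiers with Steiner nodes. arXiv:2602.12645, 2026.

\bibitem[CZ26]{CZ26} Q.~Chen and W.~Zhu. Almost tight hardness of approximation for $0$-Extension. arXiv:2611.33928, 2026.

\bibitem[EGK+14]{EGK14} M.~Englert, A.~Gupta, R.~Krauthgamer, H.~R\"acke, I.~Talgam-Cohen, and K.~Talwar. Vertex sparsifiers: new results from old techniques. \emph{SIAM J. Comput.} 43, 2014.

\bibitem[ES63]{ES63} P.~Erd\H{o}s and H.~Sachs. Regul\"are Graphen gegebener Taillenweite mit minimaler Knotenzahl. \emph{Wiss. Z. Martin-Luther-Univ. Halle-Wittenberg Math.-Natur. Reihe} 12, 1963.

\bibitem[FHRT03]{FHRT03} J.~Fakcharoenphol, C.~Harrelson, S.~Rao, and K.~Talwar. An improved approximation algorithm for the 0-extension problem. \emph{SODA}, 2003.

\bibitem[Kar98]{Kar98} A.~V. Karzanov. Minimum 0-extensions of graph metrics. \emph{European J. Combin.} 19, 1998.

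\bibitem[Kho02]{Kho02} S.~Khot. On the power of unique 2-prover 1-round games. \emph{STOC}, 2002.

\bibitem[KKMR09]{KKMR09} H.~Karloff, S.~Khot, A.~Mehta, and Y.~Rabani. On earthmover distance, metric labeling, and 0-extension. \emph{SIAM J. Comput.} 39, 2009.

\bibitem[Laa00]{Laa00} T.~J. Laakso. Ahlfors $Q$-regular spaces with arbitrary $Q>1$ admitting weak Poincar\'e inequality. \emph{Geom. Funct. Anal.} 10, 2000.

\bibitem[LN05]{LN05} J.~R. Lee and A.~Naor. Extending Lipschitz functions via random metric partitions. \emph{Invent. Math.} 160, 2005.

\bibitem[MM16]{MM16} K.~Makarychev and Y.~Makarychev. Metric extension operators, vertex sparsifiers and Lipschitz extendability. \emph{Israel J. Math.} 212, 2016.

\bibitem[MN15]{MN15} M.~Mendel and A.~Naor. Expanders with respect to Hadamard spaces and random graphs. \emph{Duke Math. J.} 164, 2015.

\bibitem[MNRS08]{MNRS08} R.~Manokaran, J.~Naor, P.~Raghavendra, and R.~Schwartz. SDP gaps and UGC hardness for multiway cut, 0-extension, and metric labeling. \emph{STOC}, 2008.

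\bibitem[MWW04]{MWW04} B.~D. McKay, N.~C. Wormald, and B.~Wysocka. Short cycles in random regular graphs. \emph{Electron. J. Combin.} 11, 2004.

\bibitem[NR17]{NR17} A.~Naor and Y.~Rabani. On Lipschitz extension from finite subsets. \emph{Israel J. Math.} 219, 2017.

\bibitem[Ope26]{OAI26} OpenAI. The Unique Games Theorem. Preprint, \url{https://github.com/openai/math}, September 2026.

\bibitem[ST21]{ST21} R.~Schwartz and N.~Tur. The metric relaxation for $0$-Extension admits an $\Omega(\log^{2/3}k)$ gap. \emph{STOC}, 2021.

\end{thebibliography}

\end{document}
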